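\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dv}{div}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\dtv}{d_{\mathrm{TV}}}

\title{On the mixing time of the Karzanov--Khachiyan chain\\ for linear extensions and standard tableaux}
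\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Karzanov--Khachiyan chain samples a linear extension of a poset by repeatedly exchanging adjacent incomparable elements. In 2004, Wilson showed that its largest mixing time over posets with $n$ elements lies asymptotically between $\pi^{-2}n^3\log n$ and $4\pi^{-2}n^3\log n$. We prove that it is $\pi^{-2}n^3\log n+O(n^3)$, both in total variation and in the $L^2$ distance. The result follows from an asymptotically sharp logarithmic Sobolev inequality for the chain. To obtain it, we show that every order polytope has the same logarithmic Sobolev constant as the cube. Lastly, we prove cutoff for disjoint unions of two arbitrary posets of comparable sizes, which include many skew shapes.
\end{abstract}

\section{Introduction}

Linear extensions of posets are a common generalization of permutations, lattice paths and standard Young tableaux. Computing their number $e(P)$ is \#P-complete \cite{BW}, so in general one estimates this number, and statistics of a typical linear extension, by random sampling.

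In 1991, Karzanov and Khachiyan \cite{KK} studied the following Markov chain. Write a linear extension of an $n$-element poset $P$ as a word $w_1w_2\cdots w_n$. Choose $k\in\{1,\ldots,n-1\}$ uniformly, and if $w_k$ and $w_{k+1}$ are incomparable, exchange them with probability $1/2$. Let $\tmix(P,\varepsilon)$ be the number of steps needed to come within $\varepsilon$ of the uniform distribution in total variation, from the worst initial word. Using the geometry of the order polytope, they proved that this number is $O(n^6\log n)$. Matthews \cite{Mat} gave a different sampler based on the same polytope. Bubley and Dyer \cite{BD} later used path coupling to obtain the bound $O(n^3\log n)$ for a variant in which $k$ is not uniform. For the original chain, the best general bounds that we know of are the following.

\begin{theorem}[Wilson \cite{Wil}]\label{thm:wilson}
Fix $0<\varepsilon<1$. With the maximum taken over all posets with $n$ elements,
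\[
\Bigl(\frac{1}{\pi^2}-o(1)\Bigr)n^3\log n\;\le\;\max_P\,\tmix(P,\varepsilon)\;\le\;\Bigl(\frac{4}{\pi^2}+o(1)\Bigr)n^3\log n .
\]
\end{theorem}

The lower bound comes from the antichain, where the chain is the \emph{adjacent transposition shuffle}. Wilson conjectured that the lower bound is the truth for this shuffle. Lacoin \cite{Lac} proved this conjecture and its analogue for the \emph{exclusion process}, which is the case of two disjoint chains. His proof relies on monotonicity and censoring for the height functions of these two models. It leaves open the constant in Theorem~\ref{thm:wilson}, that is, whether imposing order relations can make the shuffle asymptotically slower. Here we show that it cannot.

\subsection{The largest mixing time}
Let $t_2$ and $t_\infty$ be the mixing times for the stronger $L^2$ and $L^\infty$ distances (see Section~\ref{sec:chain}).

\begin{theorem}\label{thm:main}
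Fix $0<\varepsilon<1$. With the maximum taken over all posets with $n$ elements,
\[
\max_P\,\tmix(P,\varepsilon)=\frac{1}{\pi^2}\,n^3\log n+O(n^3).
\]
The same formula holds for $t_2$, and it holds for $t_\infty$ with $2/\pi^2$ in place of $1/\pi^2$.
\end{theorem}

The upper bound is explicit for every $n$, and it improves when $P$ has few linear extensions (see Theorem~\ref{thm:explicit}).

\subsection{Logarithmic Sobolev inequalities}
Let $\cE$ be the Dirichlet form of the chain in which each allowed exchange occurs at rate one. Throughout the paper we put
\begin{equation}\label{eq:params}
\Lambda=1+\log e(P),\qquad \eta=(\Lambda/n^2)^{1/3},\qquad \gamma=(1+\eta)(1+3\eta).
\end{equation}
Since $e(P)\le n!$, we have $\gamma=1+O\bigl((\log n/n)^{1/3}\bigr)$ uniformly in $P$.

\begin{theorem}\label{thm:lsi}
For every poset $P$ with $n\ge2$ elements and every real function $g$ on its linear extensions,
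\[
\Ent(g^2)\le\gamma\,\frac{2n^2}{\pi^2}\,\cE(g).
\]
If $P$ is disconnected, then $\gamma$ cannot be replaced by a number smaller than $1$.
\end{theorem}

For the exclusion process, an inequality of order $n^2$ with an unspecified constant is classical (see \cite{LY}). The precise constant matters here, because it becomes the constant of Theorem~\ref{thm:main}. We derive it from an exact result on Stanley's \emph{order polytope} $\cO(P)$, equipped with the uniform probability measure.

\begin{theorem}\label{thm:polytope}
For every poset $P$ with $n\ge2$ elements and every $G\in H^1(\cO(P))$,
\[
\Ent(G^2)\le\frac{2}{\pi^2}\,\|\nabla G\|^2 .
\]
The constant $2/\pi^2$ is optimal for every $P$.
\end{theorem}

For the antichain, $\cO(P)$ is a cube, and the theorem follows by taking products from the known inequality on an interval (see \cite{EY}). A general order polytope has no product structure. What we use instead is that the Neumann boundary condition on $\cO(P)$ is preserved when one function is applied to each coordinate of a gradient (Lemma~\ref{lem:fields}).

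\subsection{Cutoff}
A sequence of chains has \emph{cutoff} if the leading term of its mixing time does not depend on $\varepsilon$. The next result extends the cutoff theorem of \cite{Lac} for the shuffle to unions of two arbitrary posets.

\begin{corollary}\label{cor:cutoff}
For each $n$, let $P_n$ be a disjoint union of two posets with $k_n$ and $n-k_n$ elements, where $k_n\le n/2$. Fix $0<\varepsilon<1$.
\begin{itemize}
\item[(i)] If $k_n/n$ is bounded away from zero, then $\tmix(P_n,\varepsilon)=\pi^{-2}n^3\log n+O(n^3)$.
\item[(ii)] If $k_n\to\infty$ and $\log\log e(P_n)\sim\log k_n$, then $\tmix(P_n,\varepsilon)\sim\pi^{-2}n^3\log k_n$. This applies whenever $k_n=n^{1-o(1)}$.
\end{itemize}
Both statements also hold for $t_2$ and for $t_\infty/2$.
\end{corollary}

\subsection*{Outline}
Section~\ref{sec:prelim} fixes notation and lists the standard results that we use. In Section~\ref{sec:polytope} we prove Theorem~\ref{thm:polytope}. In Section~\ref{sec:transfer} we approximate a function of linear extensions by a function on the order polytope with almost no increase of energy, and deduce Theorem~\ref{thm:lsi}. Section~\ref{sec:mixing} has the bounds on mixing times. Section~\ref{sec:final} discusses the questions that remain.

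\section{Preliminaries}\label{sec:prelim}

All logarithms are natural. On a probability space we write $\|f\|_q$ for the $L^q$ norm, $\|f\|=\|f\|_2$, and $\Ent(f)=\E[f\log f]-\E f\,\log\E f$ for $f\ge0$. From now on $P$ is a poset with $n\ge2$ elements.

\subsection{Linear extensions and the chain}\label{sec:chain}
Let $\cL(P)$ be the set of linear extensions of $P$, written as words and given the uniform measure. For $1\le k<n$, let $\tau_k$ be the involution of $\cL(P)$ that exchanges $w_k$ and $w_{k+1}$ if they are incomparable, and fixes $w$ otherwise. It is well known that these involutions connect $\cL(P)$. We let them act on functions by composition, and define
\[
N=\sum_{k=1}^{n-1}(1-\tau_k),\qquad
\cE_k(g)=\tfrac12\,\E\bigl[(g(\tau_kw)-g(w))^2\bigr],\qquad
\cE(g)=\sum_{k=1}^{n-1}\cE_k(g)=\langle g,Ng\rangle .
\]
The transition matrix of the Karzanov--Khachiyan chain is $K=1-N/(2n-2)$. It is the average of the orthogonal projections $(1+\tau_k)/2$, so it is symmetric with eigenvalues in $[0,1]$.

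\begin{example}\label{ex:tableaux}
If $P$ is the poset of cells of a skew shape, then $\cL(P)$ is the set of its standard Young tableaux. The map $\tau_k$ exchanges the entries $k$ and $k+1$ unless they share a row or a column. The shape $(n,\ldots,2,1)/(n-1,\ldots,1)$ gives the antichain.
\end{example}

For $w\in\cL(P)$ let $h^w=e(P)\mathbf 1_{\{w\}}$, so that $K^mh^w$ is the density of the chain after $m$ steps from $w$. Put
\[
d_q(m)=\max_w\|K^mh^w-1\|_q,\qquad \dtv(m)=\tfrac12d_1(m).
\]
These are nonincreasing in $m$. The times $\tmix$, $t_2$ and $t_\infty$ are the least $m$ for which $\dtv(m)$, $d_2(m)$ and $d_\infty(m)$, respectively, are at most $\varepsilon$. From $K^{2m}h^w(w')-1=\langle K^mh^w-1,K^mh^{w'}-1\rangle$ we get $d_\infty(2m)=d_2(m)^2$. Hence
\begin{equation}\label{eq:times}
\tmix(P,\varepsilon)\le t_2(P,\varepsilon),\qquad
\bigl|t_\infty(P,\varepsilon)-2\,t_2(P,\sqrt\varepsilon)\bigr|\le1 .
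\end{equation}
Comparing eigenvalues also gives
\begin{equation}\label{eq:discrete}
\|K^mh^w-1\|\le\|e^{-tN}h^w-1\|\qquad\text{for }0\le t\le \frac{m}{2n}.
\end{equation}
We need the following consequences of a logarithmic Sobolev inequality, which hold for every finite reversible chain.

\begin{theorem}[{see \cite[Lem.~3.1 and Thm.~3.5]{DSC}}]\label{thm:hyper}
Suppose that $C>0$ and $\Ent(g^2)\le C\,\cE(g)$ for all $g$. Then every nonzero eigenvalue of $N$ is at least $2/C$. Moreover, $\|e^{-tN}g\|_q\le\|g\|_2$ whenever $2\le q\le1+e^{4t/C}$.
\end{theorem}

\subsection{Order polytopes}\label{sec:orderpoly}
The order polytope \cite{Sta} is
\[
\cO=\cO(P)=\{x\in[0,1]^P : x_p\le x_q\text{ whenever }p\le q\}.
\]
Each facet lies in a hyperplane of the form $x_p=0$, $x_p=1$ or $x_p=x_q$. Integrals over $\cO$ are taken with respect to the uniform probability measure.

For almost every $x\in\cO$, listing the elements of $P$ by increasing coordinate gives a linear extension $w(x)$. Let $y_1<\cdots<y_n$ be the sorted coordinates. The map $x\mapsto(w(x),y)$ cuts $\cO$ into $e(P)$ congruent simplices. Thus, for uniform $x$, the word $w(x)$ is uniform, the vector $y$ is distributed as the order statistics of $n$ independent uniform points of $[0,1]$, and the two are independent. For a function $g$ on $\cL(P)$ we write $\tilde g(x)=g(w(x))$.

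\subsection{The Neumann Laplacian}
We abbreviate $G_p=\partial G/\partial x_p$ and $G_{pq}=\partial^2G/\partial x_p\partial x_q$ for scalar functions. The components of a vector field $V$ are written $V^p$.

\begin{definition}
A vector field $V$ of class $W^{1,1}$ on a convex polytope is \emph{tangent} if the normal component of its trace vanishes on every facet.
\end{definition}

By the divergence theorem, a tangent field satisfies $\int\dv V=0$. On $\cO$, tangency means that $V^p=0$ on the facets $x_p=0$ and $x_p=1$, and that $V^p=V^q$ on the facets $x_p=x_q$.

Let $A$ be the self-adjoint operator of the form $\|\nabla G\|^2$ on $H^1(\cO)$. The following facts hold on any bounded convex domain.
\begin{itemize}
\item[(N1)] $\Dom A=\{G\in H^2:\nabla G\text{ is tangent}\}$, and $AG=-\Delta G$ \cite[Thm.~3.2.1.3]{Gri}.
\item[(N2)] For $t,\beta>0$, the operators $e^{-tA}$ and $(1+\beta A)^{-1}$ preserve nonnegativity, constants and integrals. Also $e^{-tA}f\to\int f$ in $L^2$ as $t\to\infty$.
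\item[(N3)] $H^2\cap L^\infty\subseteq W^{1,4}$ (the Gagliardo--Nirenberg inequality).
\end{itemize}
By (N1) and (N3), if $f\in\Dom A$ lies between two positive constants, then $\sqrt f$ and $\log f$ belong to $\Dom A$.

\section{The inequality on the order polytope}\label{sec:polytope}

In this section we prove Theorem~\ref{thm:polytope} by the heat flow method of Bakry and \'Emery \cite{BE}. The computation in each coordinate is the one-dimensional one, as in the proof of \'Emery and Yukich \cite{EY} for the circle. We begin by showing that the required integrations by parts have no boundary terms.

\subsection{Tangent vector fields}
The first lemma is the only place in this section where the shape of the facets is used.

\begin{lemma}\label{lem:fields}
Let $G\in\Dom A$ and let $\varphi\colon[0,1]\to\R$ be Lipschitz.
\begin{itemize}
\item[(i)] The fields $V^p=\varphi(x_p)G_p$ and $V^p=\varphi(x_p)G_p^2$ are tangent to $\cO$, and the first is in $H^1$.
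\item[(ii)] If $G$ lies between two positive constants, then the fields $V^p=G_p^3/G$ and $V=|\nabla G|^2\,\nabla G/G$ are tangent to $\cO$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $G_p\in H^1$ by (N1), and in (ii) also $G_p\in L^4$ by (N3). So the first field is in $H^1$, and all four are in $W^{1,1}$ by H\"older's inequality. Truncating the functions $G_p$ shows that the traces of the fields are given by the same formulas.

On a facet $x_p=0$ or $x_p=1$ we have $G_p=0$, and so $V^p=0$. On a facet $x_p=x_q$ we have both $G_p=G_q$ and $\varphi(x_p)=\varphi(x_q)$, and so $V^p=V^q$.
\end{proof}

The second lemma is known for polygons and three-dimensional polyhedra (see \cite{Gri,CD}). We include a proof that works in every dimension.

\begin{lemma}\label{lem:bochner}
If $V\in H^1$ is tangent to $\cO$, then
\[
\int(\dv V)^2=\int\sum_{p,q}\partial_pV^q\,\partial_qV^p\;\le\;\int\sum_{p,q}(\partial_qV^p)^2 .
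\]
In particular, $\|AG\|^2=\int\sum_{p,q}G_{pq}^2$ for $G\in\Dom A$.
\end{lemma}

\begin{proof}
Only the first equality needs proof. The bilinear form
\[
Q(V,W)=\int\Bigl(\dv V\,\dv W-\sum_{p,q}\partial_pV^q\,\partial_qW^p\Bigr)
\]
is continuous on $H^1$ and invariant under orthogonal changes of coordinates. We must show that $Q(V,V)=0$.

The fields $V\min(1,M/|V|)$ are tangent and converge to $V$ in $H^1$ as $M\to\infty$. So we may assume that $V$ is bounded. Let $d(x)$ be the distance from $x$ to the union of the faces of codimension two. For small $a>0$, define $\chi_a$ to be $0$ where $d\le a^2$, to be $1$ where $d\ge a$, and to be $\log(d/a^2)/\log(1/a)$ in between. The set $\{d\le r\}$ has volume $O(r^2)$, so $\int|\nabla\chi_a|^2=O(1/\log(1/a))$. Hence $\chi_aV\to V$ in $H^1$ as $a\to0$, and we may assume that $V$ vanishes near these faces.

By a partition of unity, it now suffices to show that $Q(V,W)=0$ for tangent $H^1$ fields with compact support in $\R^n$ or in a closed half-space $\{z_n\ge0\}$. On $\R^n$ this follows from two integrations by parts for smooth fields, and then by density. On the half-space, extend the first $n-1$ components evenly and the last component oddly. The extended fields are in $H^1(\R^n)$, since their last components have zero trace. The integrand of $Q$ becomes even in $z_n$, so this case follows from the previous one.
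\end{proof}

\subsection{Proof of Theorem~\ref{thm:polytope}}
The same computation gives a second inequality, which is stronger at large energy. Inequalities of this form are standard (see \cite[Ch.~6]{BGL}). We use it only for the error term in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:dimension}
For every nonzero $G\in H^1(\cO)$,
\[
\Ent(G^2)\le n\,\|G\|^2\log\Bigl(1+\frac{4\,\|\nabla G\|^2}{\pi^2n\,\|G\|^2}\Bigr).
\]
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:polytope} and Proposition~\ref{prop:dimension}]
By truncating $|G|$ and applying Fatou's lemma, we may assume that $G$ lies between two positive constants. We also normalize so that $\|G\|=1$. By (N2), the function $f=f_t=e^{-tA}G^2$ has integral one and lies between two positive constants that do not depend on $t$. Put $g=\sqrt f$ and
\[
I(t)=\int\frac{|\nabla f|^2}{f}=4\int|\nabla g|^2 .
\]
Since $f_t\to G^2$ in $H^1$ as $t\to0$, the function $I$ is continuous at $0$, with $I(0)=4\|\nabla G\|^2$. For $t>0$ we have $I=\langle Af,\log f\rangle=-\frac{d}{dt}\Ent(f_t)$. Therefore
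\begin{equation}\label{eq:debruijn}
\Ent(G^2)=\int_0^\infty I(t)\,dt .
\end{equation}

Fix $t>0$. Both $\log f$ and $g$ are in $\Dom A$, so
\[
-I'=\langle A^2f,\log f\rangle+\langle Af,Af/f\rangle
=\int\Delta f\,\Bigl(\Delta\log f+\frac{\Delta f}{f}\Bigr)
=8\int\Bigl((\Delta g)^2+\frac{|\nabla g|^2\Delta g}{g}\Bigr).
\]
By Lemma~\ref{lem:bochner}, $\int(\Delta g)^2=\int\sum_{p,q}g_{pq}^2$. The tangent field $|\nabla g|^2\nabla g/g$ gives
\[
\int\frac{|\nabla g|^2\Delta g}{g}=\int\Bigl(\frac{|\nabla g|^4}{g^2}-2\sum_{p,q}\frac{g_pg_qg_{pq}}{g}\Bigr).
\]
Combining these and discarding the terms with $p\ne q$, we obtain
\begin{equation}\label{eq:fisher}
-I'=8\int\sum_{p,q}\Bigl(g_{pq}-\frac{g_pg_q}{g}\Bigr)^2\ge8J,
\qquad\text{where}\quad J=\int\sum_p\Bigl(g_{pp}-\frac{g_p^2}{g}\Bigr)^2 .
\end{equation}

Next, the tangent field $V^p=g_p^3/g$ gives $3\int\sum_pg_p^2g_{pp}/g=\int\sum_pg_p^4/g^2$. Hence
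\[
J=\int\sum_p\Bigl(g_{pp}^2+\frac{g_p^4}{3g^2}\Bigr)\ge\int\sum_pg_{pp}^2 .
\]
For $0<\omega<\pi$ let $\varphi(s)=\omega\tan\bigl(\omega(s-\frac12)\bigr)$, so that $\varphi'=\omega^2+\varphi^2$. The tangent field $V^p=\varphi(x_p)g_p^2$ gives
\[
0\le\int\sum_p\bigl(g_{pp}+\varphi(x_p)g_p\bigr)^2
=\int\Bigl(\sum_pg_{pp}^2-\omega^2|\nabla g|^2+\dv V\Bigr)
=\int\sum_pg_{pp}^2-\frac{\omega^2I}{4}.
\]
Letting $\omega\to\pi$, we conclude that $-I'\ge2\pi^2I$. By \eqref{eq:debruijn}, $\Ent(G^2)\le I(0)/(2\pi^2)$, which is the inequality of Theorem~\ref{thm:polytope}.

Since $\|g\|=1$, two applications of the Cauchy--Schwarz inequality also give
\[
J\ge\frac1n\int\Bigl(\Delta g-\frac{|\nabla g|^2}{g}\Bigr)^2
\ge\frac1n\Bigl(\int\bigl(g\Delta g-|\nabla g|^2\bigr)\Bigr)^2=\frac{I^2}{4n}.
\]
Thus $-I'\ge2I^2/n$. Averaging our two bounds gives $-I'\ge\pi^2I+I^2/n$, or equivalently
\[
I\le-\frac{d}{dt}\,n\log\Bigl(1+\frac{I}{\pi^2n}\Bigr).
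\]
Together with \eqref{eq:debruijn}, this proves Proposition~\ref{prop:dimension}.

Finally, $U(x)=\sum_p\cos(\pi x_p)$ has a tangent gradient and satisfies $AU=\pi^2U$. So $\int U=0$ and $\|\nabla U\|^2=\pi^2\|U\|^2$. As $a\to0$ we have $\Ent((1+aU)^2)\sim2a^2\|U\|^2$, which shows that $2/\pi^2$ is optimal.
\end{proof}

\section{From linear extensions to the order polytope}\label{sec:transfer}

The function $\tilde g$ is piecewise constant, so Theorem~\ref{thm:polytope} does not apply to it. The aim of this section is to smooth it while keeping the sharp constant.

\begin{proposition}\label{prop:smoothing}
Let $0<\delta\le1$ and $\beta=\delta^2/10$. Given a function $g$ on $\cL(P)$, let $G=(1+\beta A)^{-1}\tilde g$. Then
\[
\|\nabla G\|^2+\frac1\beta\,\|\tilde g-G\|^2\le\Bigl(n^2+\frac{3n}{\delta}\Bigr)\cE(g).
\]
\end{proposition}

We compare both sides with the variance of $\tilde g$ on the cells of a randomly shifted grid of mesh $\delta$. The general plan of treating fine and coarse scales separately is familiar from conservative particle systems (see \cite{LY,GOVW}).

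\subsection{A weighted Poincar\'e inequality}
The next lemma is the spectral form of the path coupling argument of Bubley and Dyer \cite{BD}. We give the proof because we need the exact constant.

\begin{lemma}\label{lem:poincare}
For every poset $R$ with $r$ elements and every function $g$ on $\cL(R)$,
\[
\Var(g)\le\frac12\sum_{k=1}^{r-1}k(r-k)\,\cE_k(g).
\]
\end{lemma}

\begin{proof}
Put $c_k=k(r-k)$ for $0\le k\le r$. It suffices to show that $\mu\ge2$ whenever $g$ is nonconstant and $\sum_kc_k(1-\tau_k)g=\mu g$.

Consider the pairs $w,w'\in\cL(R)$ that differ by exchanging the letters in two positions $i<j$. Choose a pair that maximizes $M=(g(w')-g(w))/(j-i)$. Then $M>0$, and each $\tau_k$ changes $g$ by at most $M$. Let
\[
D=g(w')-g(w),\qquad D_k=g(\tau_kw')-g(\tau_kw).
\]
There are four cases.
\begin{itemize}
\item If $k\notin\{i-1,i,j-1,j\}$, then $\tau_kw$ and $\tau_kw'$ still differ in positions $i,j$. So $D_k\le D$.
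\item Let $k\in\{i-1,j\}$. If $\tau_k$ changes both words, the new words differ in two positions at distance $j-i+1$. Otherwise it changes at most one word. Either way $D_k\le D+M$.
\item Let $j>i+1$ and $k\in\{i,j-1\}$. A letter strictly between positions $i$ and $j$ is incomparable to $w_i$ and $w_j$, because it precedes each of them in one word and follows it in the other. So $\tau_k$ changes both words, the distance drops by one, and $D_k\le D-M$.
\item If $j=i+1$ and $k=i$, then $D_k=-D=D-2M$.
\end{itemize}
Since $c_0=c_r=0$ and $c_k-c_{k-1}=r+1-2k$, we get
\[
\mu D=\sum_kc_k(D-D_k)\ge M\,(c_i-c_{i-1}+c_{j-1}-c_j)=2M(j-i)=2D.\qedhere
\]
\end{proof}

\subsection{A random grid}
Let $\theta$ be uniform in $[0,\delta)$. The points of $\theta+\delta\mathbb Z$ cut $[0,1]$ into intervals, and the hyperplanes $x_p\in\theta+\delta\mathbb Z$ cut $\cO$ into convex polytopes that we call \emph{cells}. Let $\Pi_\theta$ be the operator that replaces a function by its average on each cell.

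\begin{lemma}\label{lem:grid}
For every function $g$ on $\cL(P)$,
\[
\E_\theta\,\|\tilde g-\Pi_\theta\tilde g\|^2\le\frac{\delta^2}{12}\Bigl(n^2+\frac{3n}{\delta}\Bigr)\cE(g).
\]
\end{lemma}

\begin{proof}
Fix $\theta$. A cell assigns the elements of $P$ to the intervals in an order-preserving way. Let $R_1,R_2,\ldots$ be the induced subposets assigned to the successive intervals. Relations between different $R_i$ hold automatically, so the cell is a product of scaled copies of the polytopes $\cO(R_i)$. For $x$ uniform in the cell, $w(x)$ is therefore a concatenation of independent uniform linear extensions of the $R_i$.

Let $\nu_k$ be the number of pairs $(i,j)$ with $i\le k<j$ such that $y_i$ and $y_j$ lie in the same interval. If $k$ is the $a$th position of a block of size $r$, then $\nu_k=a(r-a)$. By subadditivity of the variance for product measures and Lemma~\ref{lem:poincare}, the variance of $\tilde g$ on the cell is at most the average over the cell of
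\[
\frac14\sum_k\nu_k\,\bigl(g(\tau_kw(x))-g(w(x))\bigr)^2 .
\]
Now $\nu_k$ depends only on $y$ and $\theta$, which are independent of $w(x)$. Averaging over the cells and over $\theta$ gives
\begin{equation}\label{eq:nu}
\E_\theta\,\|\tilde g-\Pi_\theta\tilde g\|^2\le\frac12\sum_k\E[\nu_k]\,\cE_k(g).
\end{equation}

Given $y$, the points $y_i<y_j$ lie in the same interval with probability $(1-(y_j-y_i)/\delta)_+$. The difference $y_j-y_i$ has the same law as $y_{j-i}$, and at most $l$ pairs with $i\le k<j$ have $j-i=l$. Let $B_s=\#\{l:y_l\le s\}$, a binomial variable with parameters $n$ and $s$. Then
\begin{align*}
\E[\nu_k]&\le\sum_{l=1}^nl\;\E\Bigl(1-\frac{y_l}{\delta}\Bigr)_+
=\frac1\delta\int_0^\delta\E\binom{B_s+1}{2}\,ds\\
&=\frac1\delta\int_0^\delta\Bigl(\binom n2s^2+ns\Bigr)ds
\le\frac{n^2\delta^2}{6}+\frac{n\delta}{2}.
\end{align*}
Substituting this in \eqref{eq:nu} finishes the proof.
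\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:smoothing}]
Let $S$ be the left side of the claimed inequality. We have $G\in\Dom A$ and $\tilde g-G=\beta AG$, so
\begin{equation}\label{eq:S}
S=\|\nabla G\|^2+\beta\|AG\|^2=\langle\tilde g,AG\rangle .
\end{equation}
Define $\varphi_\theta(s)=6u(1-u)$, where $u$ is the fractional part of $(s-\theta)/\delta$. This function is Lipschitz and vanishes on $\theta+\delta\mathbb Z$. For fixed $s$ the variable $u$ is uniform in $[0,1)$, and so
\begin{equation}\label{eq:moments}
\E_\theta\,\varphi_\theta=1,\qquad
\E_\theta\,\varphi_\theta'=\E_\theta\,\varphi_\theta\varphi_\theta'=0,\qquad
\E_\theta\,\varphi_\theta^2=\frac65,\qquad
\E_\theta\,(\varphi_\theta')^2=\frac{12}{\delta^2}.
\end{equation}

Consider the field $V_\theta^p=\varphi_\theta(x_p)G_p$. Its derivatives are
\[
\partial_qV_\theta^p=\mathbf 1_{p=q}\,\varphi_\theta'(x_p)\,G_p+\varphi_\theta(x_p)\,G_{pq}.
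\]
By \eqref{eq:moments}, we have $\E_\theta\dv V_\theta=\Delta G$. By Lemma~\ref{lem:fields}, the field is in $H^1$ and is tangent to $\cO$. So Lemma~\ref{lem:bochner} and \eqref{eq:moments} give
\begin{equation}\label{eq:divbound}
\E_\theta\,\|\dv V_\theta\|^2\le\frac{12}{\delta^2}\,\|\nabla G\|^2+\frac65\,\|AG\|^2=\frac{12}{\delta^2}\,S .
\end{equation}
Moreover, $V_\theta^p$ vanishes on the hyperplanes $x_p\in\theta+\delta\mathbb Z$. Thus $V_\theta$ is tangent to every cell, and $\Pi_\theta\dv V_\theta=0$. From \eqref{eq:S} we obtain
\[
S=-\E_\theta\,\langle\tilde g,\dv V_\theta\rangle=-\E_\theta\,\langle\tilde g-\Pi_\theta\tilde g,\dv V_\theta\rangle .
\]
The Cauchy--Schwarz inequality, Lemma~\ref{lem:grid} and \eqref{eq:divbound} now yield $S^2\le(n^2+3n/\delta)\,\cE(g)\,S$, as required.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lsi}}
It remains to compare the entropies of $g^2$ and $G^2$. A rough estimate is enough, because $\Lambda$ is much smaller than $n^2$.

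\begin{lemma}\label{lem:entropy}
Let $g\ge0$, let $\beta>0$ and let $G=(1+\beta A)^{-1}\tilde g$. Then
\[
\sqrt{\Ent(g^2)}\le\sqrt{\Ent(G^2)}+\sqrt{2\Lambda}\;\|\tilde g-G\| .
\]
\end{lemma}

\begin{proof}
We may assume that $M=\max g$ is positive. Put $c=\|G\|$. By (N2) we have $0\le G\le M$ and $c\ge\int G=\E g\ge M/e(P)$. Define
\[
\psi(z)=z\log z-z+1\ge0,\qquad F(s)=c\sqrt{\psi(s^2/c^2)} .
\]
For any bounded $f\ge0$, a direct calculation gives $\|F(f)\|^2=\Ent(f^2)+F(\|f\|)^2$. Hence $\Ent(g^2)\le\|F(\tilde g)\|^2$ and $\Ent(G^2)=\|F(G)\|^2$. By the triangle inequality, it suffices to show that $F$ is $\sqrt{2\Lambda}$-Lipschitz on $[0,M]$.

For $z=s^2/c^2\notin\{0,1\}$ we have $F'(s)^2=z\log^2z/\psi(z)$. If $z<1$, this is at most $2$, since $2\psi(z)-z\log^2z$ has derivative $-\log^2z$ and vanishes at $z=1$. If $z>1$, it is at most $2+\log z$, since
\[
(2+\log z)\,\psi(z)-z\log^2z=(z+1)\log z-2(z-1)\ge0 .
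\]
On $[0,M]$ we have $z\le e(P)^2$, and so $F'(s)^2\le2\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lsi}]
Since $\cE(|g|)\le\cE(g)$, we may assume that $g\ge0$. Take $\delta$, $\beta$ and $G$ as in Proposition~\ref{prop:smoothing}. By Lemma~\ref{lem:entropy}, Theorem~\ref{thm:polytope} and the Cauchy--Schwarz inequality,
\begin{align*}
\Ent(g^2)&\le\Bigl(\frac{\sqrt2}{\pi}\|\nabla G\|+\sqrt{2\Lambda}\,\|\tilde g-G\|\Bigr)^2
\le\Bigl(\frac{2}{\pi^2}+2\Lambda\beta\Bigr)\Bigl(\|\nabla G\|^2+\frac1\beta\|\tilde g-G\|^2\Bigr)\\
&\le\frac{2n^2}{\pi^2}\,\bigl(1+\Lambda\delta^2\bigr)\Bigl(1+\frac{3}{n\delta}\Bigr)\cE(g).
\end{align*}
The last step uses Proposition~\ref{prop:smoothing} and $\pi^2<10$. The choice $\delta=(n\Lambda)^{-1/3}$ gives $\Lambda\delta^2=1/(n\delta)=\eta$, which proves the inequality.

Now let $P$ be the disjoint union of nonempty posets $P'$ and $P''$. Following Wilson \cite{Wil}, define
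\begin{equation}\label{eq:Phi}
u_i=\cos\frac{\pi(i-\frac12)}{n},\qquad \Phi(w)=\sum_{i\,:\,w_i\in P'}u_i,\qquad \lambda_n=2-2\cos\frac\pi n .
\end{equation}
The map $\tau_k$ always exchanges entries $k$ and $k+1$ of the indicator vector of $\{i:w_i\in P'\}$. Also $2u_i-u_{i-1}-u_{i+1}=\lambda_nu_i$, with $u_0=u_1$ and $u_{n+1}=u_n$. Hence $N\Phi=\lambda_n\Phi$, and $\Phi\ne0$. By Theorem~\ref{thm:hyper}, every admissible constant $C$ satisfies $C\ge2/\lambda_n\ge2n^2/\pi^2$.
\end{proof}

Smoothing at the scale $\delta=1/n$ transfers Proposition~\ref{prop:dimension} in the same way.

\begin{corollary}\label{cor:nash}
If $g\ge0$ and $\|g\|=1$, then
\[
\Ent(g^2)\le2n\log\bigl(1+2n\,\cE(g)\bigr)+2\Lambda\,\cE(g).
\]
\end{corollary}

\begin{proof}
For $\delta=1/n$, Proposition~\ref{prop:smoothing} gives $\|\nabla G\|^2\le4n^2\cE(g)$ and $\|\tilde g-G\|^2\le\frac25\cE(g)$. We have $\|G\|\le1$, and $a\log(1+b/a)$ is nondecreasing in $a>0$ for $b\ge0$. Since $16/\pi^2<2$, Proposition~\ref{prop:dimension} gives $\Ent(G^2)\le n\log(1+2n\cE(g))$. Finally, Lemma~\ref{lem:entropy} gives $\Ent(g^2)\le2\Ent(G^2)+4\Lambda\|\tilde g-G\|^2$.
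\end{proof}

\section{Mixing times}\label{sec:mixing}

\subsection{Upper bounds}

\begin{theorem}\label{thm:explicit}
Let $P$ be a poset with $n\ge2$ elements, let $\Lambda$ and $\gamma$ be as in \eqref{eq:params}, and let $c\ge0$. Then $d_2(m)\le e^{1-c}$ provided that
\[
m\ge\frac{\gamma n^3}{\pi^2}\bigl(\log\Lambda+2c\bigr)
\qquad\text{or}\qquad
m\ge6n^3+\frac{\gamma n^3}{\pi^2}\bigl(\log(4n)+2c\bigr).
\]
\end{theorem}

We write $C=2\gamma n^2/\pi^2$ and call $h$ a \emph{density} if $h\ge0$ and $\E h=1$. The proof has two steps. The first is the hypercontractivity argument of Diaconis and Saloff-Coste \cite{DSC}.

\begin{lemma}\label{lem:late}
Let $h$ be a density with $\|h\|^2\le e^L$, where $L\ge1$, and let $c\ge0$. Then $\|e^{-tN}h-1\|\le e^{1-c}$ for $t\ge\frac C4(\log L+2c)$.
\end{lemma}

\begin{proof}
Let $s=\frac C4\log L$ and $q=1+L$, and let $q'$ be the conjugate exponent. By Theorems~\ref{thm:lsi} and~\ref{thm:hyper}, duality and H\"older's inequality,
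\[
\|e^{-sN}h-1\|\le\|e^{-sN}h\|\le\|h\|_{q'}\le\|h\|_1^{1-2/q}\,\|h\|_2^{2/q}\le e^{L/q}\le e .
\]
The nonzero eigenvalues of $N$ are at least $2/C$. So a further time $Cc/2$ multiplies the left side by at most $e^{-c}$.
\end{proof}

The second step uses Nash's method to control the beginning of the evolution.

\begin{lemma}\label{lem:early}
For every density $h$ we have $\|e^{-3n^2N}h\|^2\le e^{4n}$.
\end{lemma}

\begin{proof}
Put $h_t=e^{-tN}h$, $g=h_t/\|h_t\|$ and $\ell(t)=\log\|h_t\|^2$. Then $\ell(0)\le\Lambda$ and $\ell'=-2\cE(g)\le0$, so we may assume that $\Lambda>4n$. Jensen's inequality for the measure with density $g^2$ gives $\Ent(g^2)\ge-2\log\E g=\ell$. By Corollary~\ref{cor:nash},
\[
\ell\le2n\log(1+n|\ell'|)+\Lambda|\ell'| .
\]
One of the two terms on the right is at least $\ell/2$. So, as long as $\ell>0$,
\[
\frac{1}{|\ell'|}\le\frac{n}{e^{\ell/(4n)}-1}+\frac{2\Lambda}{\ell}.
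\]
Integrating over $4n\le\ell\le\Lambda$, we see that the time needed to reach $\ell\le4n$ is at most
\[
4n^2\int_1^\infty\frac{ds}{e^s-1}+2\Lambda\log\frac{\Lambda}{4n}\le2n^2+\frac{\Lambda^2}{2n}\le3n^2 .
\]
Here we used that the integral equals $-\log(1-1/e)<1/2$, and that $\Lambda\le1+(n-1)\log n\le n^{3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
By \eqref{eq:discrete}, it suffices to bound $\|e^{-tN}h^w-1\|$ at $t=m/(2n)$. Under the first condition, apply Lemma~\ref{lem:late} to $h^w$ with $L=\Lambda$. Under the second, apply it to $e^{-3n^2N}h^w$ with $L=4n$, as Lemma~\ref{lem:early} allows.
\end{proof}

\subsection{Lower bounds}
The matching lower bound is due to Wilson. We repeat his argument in order to record the error term.

\begin{proposition}[Wilson \cite{Wil}]\label{prop:lower}
Let $P$ be a disjoint union of posets $P'$ and $P''$ with $k$ and $n-k$ elements, where $n\ge3$ and $1\le k\le n/2$. For $0<\varepsilon<1$,
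\[
\tmix(P,\varepsilon)\ge\frac{1}{\pi^2}\,n^3\log k-O(n^3),
\]
where the implied constant depends only on $\varepsilon$.
\end{proposition}

\begin{proof}
The function $\Phi$ of \eqref{eq:Phi} satisfies $K\Phi=\rho\Phi$, where $\rho=1-\lambda_n/(2n-2)\in(0,1)$. Start the chain $(W_m)$ at a word that lists $P'$ first. Then
\[
\E\,\Phi(W_m)=\rho^m\,\frac{\sin(\pi k/n)}{2\sin(\pi/(2n))}\ge\frac{2k}{\pi}\,\rho^m .
\]
One step changes $\Phi$ with probability at most $k/(n-1)$, and by at most $\pi/n$. Hence
\[
\Var\Phi(W_{m+1})\le\rho^2\Var\Phi(W_m)+\frac{k\pi^2}{n^2(n-1)} .
\]
Since $1-\rho^2\ge1-\rho$ and $\lambda_n\ge4/n^2$, it follows that $\Var\Phi(W_m)\le5k$ for all $m$. Letting $m\to\infty$, we see that under the uniform measure $\Phi$ has mean zero and variance at most $5k$.

Apply Chebyshev's inequality to the event $\{\Phi\ge k\rho^m/\pi\}$ under both measures. This gives $\dtv(m)\ge1-100/(k\rho^{2m})$. The result follows because $-2\log\rho=\pi^2n^{-3}(1+O(1/n))$.
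\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:cutoff}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $\gamma\log n=\log n+o(1)$ uniformly in $P$. So the second bound of Theorem~\ref{thm:explicit}, with $c=1+\log(1/\varepsilon)$, gives
\begin{equation}\label{eq:upper}
\tmix(P,\varepsilon)\le t_2(P,\varepsilon)\le\frac{1}{\pi^2}\,n^3\log n+O(n^3)
\end{equation}
for every $P$. Proposition~\ref{prop:lower}, applied to the antichain with $k=\lfloor n/2\rfloor$, gives the matching lower bound. The statement on $t_\infty$ follows from \eqref{eq:times}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cutoff}]
The lower bounds are Proposition~\ref{prop:lower}. The upper bound in (i) is \eqref{eq:upper}. In (ii) we have $\log\Lambda\sim\log k_n$, so the first bound of Theorem~\ref{thm:explicit} applies. Since $2^{k_n}\le\binom{n}{k_n}\le e(P_n)\le n!$, the hypothesis of (ii) holds when $k_n=n^{1-o(1)}$. The statements on $t_2$ and $t_\infty$ again follow from \eqref{eq:times}.
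\end{proof}

\begin{example}
By Example~\ref{ex:tableaux}, Theorem~\ref{thm:main} remains true if the maximum is restricted to skew shapes with $n$ cells. By Corollary~\ref{cor:cutoff}, the maximum is attained up to $O(n^3)$ by every shape with two connected components of comparable sizes, for instance a square and a staircase that touch at a corner.
\end{example}

\section{Final remarks}\label{sec:final}

\subsection{Connected posets}
Theorems~\ref{thm:lsi} and~\ref{thm:explicit} hold for all posets, but we have matching lower bounds only for disconnected ones. The function $\sum_p\cos(\pi x_p)$, which makes Theorem~\ref{thm:polytope} sharp for every $P$, depends only on the sorted coordinates and so carries no information about $w(x)$. In particular, we do not determine the mixing time for standard tableaux of a large square or staircase. It would be interesting to know whether these chains have cutoff.

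\subsection{The exact logarithmic Sobolev constant}
Can the constant in Theorem~\ref{thm:lsi} be replaced by $2/\lambda_n$ for every $P$? This value would be optimal for all disconnected posets. If $P$ is the disjoint union of a chain and a point, the Markov chain is a quotient of the simple random walk on a cycle of length $2n$, and the answer is positive by a theorem of Chen and Sheu \cite{CS}. Our proof loses the factor $\gamma$ in Lemmas~\ref{lem:grid} and~\ref{lem:entropy}.

\subsection{Exact sampling}
Huber \cite{Hub} gave an algorithm that produces an exactly uniform linear extension in $O(n^3\log n)$ expected steps. Our argument does not construct a coupling, so it does not improve the constant for such algorithms.

\end{document}
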